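\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{clm}[lem]{Claim}
\newtheorem{defn}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calK}{\mathcal{K}}

\title{An Almost Optimal Local Algorithm for Sparse Spanning Subgraphs of Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A local sparse spanning graph algorithm decides, after a few probes to a connected $n$-vertex graph, whether a given edge belongs to one fixed connected spanning subgraph with fewer than $(1+\eps)n$ edges. For graphs of maximum degree $d$ that exclude a minor on $h$ vertices, Levi, Ron and Rubinfeld gave an algorithm with $\tilde O((h/\eps)^4d^5)$ probes. For general bounded-degree graphs and constant $\eps$, the known bounds are $\Omega(\sqrt n)$ and $\tilde O(n^{2/3})$.

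We show that in minor-free graphs
\[
 \frac{h\cdot\min\{d,h\}}{\eps}\cdot(hd/\eps)^{o(1)}
\]
probes suffice. We also prove that this is optimal, up to the last factor, whenever $\eps\le1/\min\{d,h\}$. In particular, for bounded degree the probe complexity of the problem is $(h/\eps)^{1\pm o(1)}$. On general bounded-degree graphs with constant $\eps$, the same algorithm makes $\tilde O(\sqrt n)$ probes, which closes the gap above up to logarithmic factors.

This algorithm does not control distances. A second algorithm guarantees stretch $\tilde O(h/\eps)$ with $\tilde O((h/\eps)^2d^3)$ probes.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected graph with $n$ vertices and maximum degree at most $d$. We want access to a sparse connected spanning subgraph $G'=(V,E')$ without ever computing it. Given an edge $e$, we must say whether $e\in E'$ after looking at a small part of $G$, and the answers for all edges must describe a single subgraph.

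The problem was introduced by Levi, Ron and Rubinfeld~\cite{LRR14}. A long cycle looks locally like a path, so $G'$ cannot be required to be a tree, and one allows it $(1+\eps)n$ edges. Even then $\Omega(\sqrt n)$ probes are needed in general, for constant $d$ and $\eps$~\cite{LRR14}. The best general upper bound in this setting is $\tilde O(n^{2/3})$, due to Lenzen and Levi~\cite{LL18}.

If $G$ excludes a minor on $h$ vertices, the number of probes can be independent of $n$. Levi, Ron and Rubinfeld~\cite{LRR16} obtained the bound $\tilde O((h/\eps)^4d^5)$, together with stretch $\tilde O(h\log(d)/\eps)$. This leaves the question of which polynomial is the right one.

\subsection{Our Results and Techniques}

Our bounds involve the lower-order factor
\[
 \Psi=\Psi(h,d,\eps)=\log(hd/\eps)\cdot 2^{\sqrt{\log(d/\eps)\log\log(hd/\eps)}}.
\]
It is always $(hd/\eps)^{o(1)}$, and it is polylogarithmic in $h$ when $d$ and $\eps$ are constant.

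The main result is an algorithm for minor-free graphs that makes $(h/\eps)\min\{d,h\}\Psi^{O(1)}$ probes and errs with probability at most $1/n$ (Theorem~\ref{thm:main}). We complement it with a lower bound of $(h/\eps)\min\{d,h,1/\eps\}2^{-O(\sqrt{\log(1/\eps)})}$ (Theorem~\ref{thm:lower}). Thus the exponents of all three parameters are optimal when $\eps\le1/\min\{d,h\}$. On arbitrary graphs the algorithm makes $d\sqrt{n/\eps}\cdot\Psi(n,d,\eps)^{O(1)}$ probes (Theorem~\ref{thm:general}). For constant $d$ and $\eps$ this is $\tilde O(\sqrt n)$, matching the lower bound of~\cite{LRR14}.

Two questions remain open, apart from the factor $\Psi^{O(1)}$. First, when $d$ and $h$ both exceed $1/\eps$, our bounds differ by a factor of $\eps\min\{d,h\}$. Second, Theorems~\ref{thm:main} and~\ref{thm:general} do not bound the stretch. We do obtain stretch $\tilde O(h/\eps)$ with $\tilde O((h/\eps)^2d^3)$ probes, by a separate and simpler algorithm (Theorem~\ref{thm:spanner}).

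\paragraph{Rejecting an edge by finding a cycle.}
The main algorithm constructs no partition of the graph. We order the edges. On query $e=\{u,v\}$ we run random walks from $u$ and from $v$ in the graph of the edges that precede $e$, and we reject $e$ if the two families of walks meet. Connectivity is then automatic. The task is to show that few edges are \emph{bad}, meaning that both endpoints lie in large components and yet the walks are unlikely to meet.

\paragraph{A walk with jumps.}
A simple random walk rarely crosses a long thin part of the graph. We therefore allow jumps between two vertices that can each find the other by a short Breadth First Search (BFS). Expensive jumps are attempted rarely, and a jump stays available when further edges arrive. With these jumps, every vertex of a large component has small electrical resistance to its surroundings.

\paragraph{A potential function.}
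For the analysis we insert the bad edges in order and put a terminal on each. The potential is the trace of a high power of the transition matrix that the walk induces on the terminals. A new terminal may raise the potential. If the walks from the two endpoints of the new edge have very different destinations, then the edge lowers it by more. When terminals are numerous the final potential is large, so for some bad edge the two walks have nearly the same destinations. For general graphs, the birthday paradox now gives a contradiction.

\paragraph{Using the excluded minor.}
In a minor-free graph we apply this argument to a subset of the bad edges on which the walk spreads almost evenly. If roughly $h$ such walks were unlikely to intersect, we could assemble independent walks into a dense minor.

\subsection{Related Work}

The model of local computation algorithms is due to Rubinfeld et al.~\cite{RTVX} and Alon et al.~\cite{ARVX}. The work closest to ours is~\cite{LRR16}. The later paper~\cite{LRR20} gives a $\poly(h/\eps)$ bound for minor-free graphs of unbounded degree. Levi and Shoshan~\cite{LS21} treat the weighted problem using the partition oracle of~\cite{KSS21}. Our bound retains a factor $d^{o(1)}$, so these algorithms remain preferable when $d$ is enormous compared with $h/\eps$.

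For general graphs, the approach of~\cite{LL18} was developed for spanners in~\cite{PRVY19,ACLP23}. Probe complexity close to $\sqrt n$ was known for expanders and for well-clusterable graphs~\cite{LRR20,LMT24,PW26}. The last two of these works use random walks.

Several ingredients of our proofs have precedents. A local version of Kruskal's rule appears in~\cite{LMRRS}. Finding cycles through collisions of walks goes back to Goldreich and Ron~\cite{GR99}. Tracking a trace under rank-one updates is in the spirit of~\cite{BSS12}, and deducing that a walk spreads from the eigenvalues of small sets is the spectral profile method~\cite{GMT06}. Lemma~\ref{lem:minor} adapts the random rounding of flows to minors of Biswal, Lee and Rao~\cite{BLR10}, with the subdivision device of Korhonen and Lokshtanov~\cite{KL24}. The extrapolation in our lower bound is modeled on Aaronson's use of the polynomial method~\cite{Aar02}.

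\section{Preliminaries}

The input $G$ is simple and connected, $V=[n]$, and $m=|E|$. A \emph{probe} $(v,i)$ returns the $i$th neighbor of $v$, or reports that there is none. We assume that $d\ge3$, $h\ge4$ and $\eps\le1/2$. Logarithms are in base $2$. A graph that excludes some minor on $h$ vertices also excludes $K_h$, so we consider only $K_h$.

\begin{defn}[\cite{LRR16}]
An \emph{$(\eps,q,\delta)$-local sparse spanning graph algorithm} for a family of graphs receives the parameters, a random seed and an edge $e$ of a connected graph $G$ in the family. It makes at most $q$ probes and accepts or rejects $e$, keeping no state between queries. For every seed, the set $E'$ of accepted edges must form a connected spanning subgraph $G'$. With probability at least $1-\delta$ over the seed, $|E'|<(1+\eps)n$.
\end{defn}

The \emph{stretch} of $G'$ is the largest ratio between a distance in $G'$ and the corresponding distance in $G$.

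Order the edges lexicographically as $e_1,\dots,e_m$. The graph at \emph{stage} $t$ is $G_t=(V,\{e_1,\dots,e_t\})$, and $\Gamma_t(x,\ell)$ is the ball of radius $\ell$ around $x$ in $G_t$. Our algorithms only compare edges and never need their indices. Degrees always refer to $G$, and $\vol(S)=\sum_{x\in S}\deg(x)$. Binary search finds a degree with $O(\log d)$ probes. In Section~\ref{sec:alg} we count this as one probe, since $\Psi$ absorbs the difference.

Norms are Euclidean or spectral unless indicated otherwise, and $\preceq$ is the positive semidefinite order. We use two known theorems.

\begin{thm}[\cite{Mad68}]\label{thm:mader}
There is $\kappa=\Theta(h\log h)$ such that every $K_h$-minor-free graph on $z$ vertices has at most $\kappa z$ edges.
\end{thm}

\begin{thm}[\cite{PRS94}]\label{thm:sep}
Every $K_h$-minor-free graph on $z\ge2$ vertices has a set of $O(h\sqrt{z\log z})$ vertices whose removal leaves components of size at most $2z/3$.
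\end{thm}

We also need an inequality for traces.

\begin{clm}\label{clm:trace}
If $0\preceq R'\preceq R$ and $\tau\ge2$ is an integer, then
$\tr (R')^\tau\le\tr R^\tau-\tr\bigl((R-R')R^{\tau-1}\bigr)\le\tr R^\tau$.
\end{clm}
\begin{proof}
Let $z_i=\tr((R')^{\tau-i}R^i)$ for $0\le i\le\tau$. By the spectral theorem, this sequence is a nonnegative combination of sequences $\alpha^{\tau-i}\beta^i$ with $\alpha,\beta\ge0$. Hence it is convex. Since $z_1-z_0=\tr((R')^{\tau-1}(R-R'))\ge0$, we get $z_0\le z_{\tau-1}\le z_\tau$.
\end{proof}

\section{The Algorithm}\label{sec:alg}

This section proves the following two theorems.

\begin{thm}\label{thm:main}
Algorithm~\ref{alg:main} is an $(\eps,q,1/n)$-local sparse spanning graph algorithm for $K_h$-minor-free graphs of maximum degree at most $d$, where
\[
 q=\frac{h\cdot\min\{d,h\}}{\eps}\cdot\Psi(h,d,\eps)^{O(1)}.
\]
Its seed has $O(q\log(qd)+\log n)$ bits, and its running time in the word-RAM model is $\poly(q)$.
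\end{thm}

\begin{thm}\label{thm:general}
With other parameters, Algorithm~\ref{alg:main} is an $(\eps,q,1/n)$-local sparse spanning graph algorithm for all graphs of maximum degree at most $d$, where $q=d\sqrt{n/\eps}\cdot\Psi(n,d,\eps)^{O(1)}$.
\end{thm}

The algorithm has two parameters, which are set in Subsection~\ref{sub:local}. One is the expected duration $k\ge2$ of a walk, a power of two. The other is the number $r$ of walks. Put $\calK=\{1,2,4,\dots,k\}$ and $\psi=\Psi(h,d,1/k)$. The definition of $\Psi$ gives
\begin{equation}\label{eq:psi}
 \bigl(\log(hdk)\bigr)^{1+\log(dk)/\log\psi}\le\psi .
\end{equation}
A vertex is \emph{large at stage $t$} if its component in $G_t$ has volume greater than $k$. The edge $e_t$ is \emph{large} if both its endpoints are large at stage $t-1$.

\subsection{The Links}

Let $\ell,c\in\calK$, let $x$ be a vertex and let $t$ be a stage. If $\deg(x)>c$, put $S_t^{\ell,c}(x)=\emptyset$. Otherwise let $t'\le t$ be the last stage at which $\vol(\Gamma_{t'}(x,2\ell))\le c$, and put
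\[
 S_t^{\ell,c}(x)=\Gamma_{t'}(x,\ell).
\]
This set is connected in $G_t$, has volume at most $c$, and can only grow with $t$.

\begin{clm}\label{clm:sets}
The set $S_t^{\ell,c}(x)$ can be computed with $O(c)$ probes. Moreover, for every vertex $z$ we have $\vol(\{x: z\in S_t^{\ell,c}(x)\})\le c$.
\end{clm}
\begin{proof}
Maintain $\Gamma_{t'}(x,2\ell)$ and the incidence lists of its vertices as $t'$ increases to $t$. Only an edge on one of these lists can change the ball. After each such edge, recompute the ball by BFS. Check the degree of a new vertex before reading its list, and stop as soon as the volume would exceed $c$. The ball only grows, so the lists that are read have total length at most $c$.

For the second assertion, among the vertices $x$ in question take one whose stage $t'$ is latest. All the others are within distance $\ell$ of $z$ in $G_{t'}$, so they lie in $\Gamma_{t'}(x,2\ell)$.
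\end{proof}

Distinct vertices $x,y$ are \emph{$(\ell,c)$-linked} at stage $t$ if $y\in S_t^{\ell,c}(x)$ and $x\in S_t^{\ell,c}(y)$. Define symmetric weights
\[
 w_t(x,y)=\one\bigl[\{x,y\}\in E(G_t)\bigr]+\sum_{\ell,c\in\calK}\frac{\deg(x)\deg(y)}{c^2}\,\one\bigl[x,y\text{ are $(\ell,c)$-linked at stage $t$}\bigr].
\]
Let $M_t$ be the positive definite matrix of the quadratic form
\[
 M_t(f)=\sum_{\{x,y\}}w_t(x,y)\bigl(f(x)-f(y)\bigr)^2+\frac1k\sum_x\deg(x)f(x)^2 .
\]
Links never disappear. Hence, if $e_t=\{u,v\}$, then
\begin{equation}\label{eq:mono}
 M_t\succeq M_{t-1}+(\one_u-\one_v)(\one_u-\one_v)^\top .
\end{equation}
The purpose of the links is the following resistance bound.

\begin{lem}\label{lem:res}
There is $\rho=\psi^{O(1)}$, with $\rho\ge1$, such that $f(x)^2\le\rho M_t(f)$ for every $f\colon V\to\mathbb R$ and every vertex $x$ that is large at stage $t$.
\end{lem}
\begin{proof}
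Normalize so that $M_t(f)=1$. Then $f$ changes by at most $1$ along an edge of $G_t$. All balls and distances below are in $G_t$. Let $\Delta(c)$ be the maximum of $|f(x)-f(y)|$ over pairs such that $y$ lies in a ball centered at $x$ of volume at most $c$. We take $\Delta(c)=0$ if there is no such pair, so $\Delta(c)=0$ for $c\le1$. Observe the following.
\begin{quote}
$(*)$ On the smallest ball around $x$ of volume greater than $c$, if there is one, $f$ differs from $f(x)$ by at most $\Delta(c)+1$.
\end{quote}

Let $K$ be the power of two in $[\psi,2\psi)$, and let $c\in\calK$. We bound $\Delta(c)$ in terms of $\Delta(c/K)$. Take $x,y$ at distance $D$ with $\vol(\Gamma_t(x,D))\le c$, so that $D<k$. Travel along a shortest path from $x$ to $y$. From a vertex $a$ at distance $D'\ge10$ from $y$, advance by $\sigma$ edges to a vertex $b$, where $\sigma$ is the largest power of two with $10\sigma\le D'$. Note that $\Gamma_t(a,10\sigma)\subseteq\Gamma_t(x,D)$. We claim that
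\begin{equation}\label{eq:step}
 |f(a)-f(b)|\le2\Delta(c/K)+K+2 .
\end{equation}

This is immediate if $\Gamma_t(a,\sigma)$ or $\Gamma_t(b,\sigma)$ has volume at most $c/K$. Otherwise, let $X\subseteq\Gamma_t(a,\sigma)$ and $Y\subseteq\Gamma_t(b,\sigma)$ be the smallest balls around $a$ and $b$ of volume greater than $c/K$. By $(*)$, it suffices to find $x'\in X$ and $y'\in Y$ with $|f(x')-f(y')|\le K$. We may therefore assume that $X\cap Y=\emptyset$. Any $x'\in X$ and $y'\in Y$ are at distance at most $3\sigma$, and their balls of radius $8\sigma$ lie in $\Gamma_t(a,10\sigma)$. So they are $(4\sigma,c)$-linked. These links have total weight $\vol(X)\vol(Y)/c^2>K^{-2}$. Since $M_t(f)=1$, one of them gives the required pair. This proves~\eqref{eq:step}.

Each advance shortens the remaining distance by at least a twentieth. After $O(\log k)$ advances at most nine edges remain. Hence
\[
 \Delta(c)+K\le O(\log k)\cdot\bigl(\Delta(c/K)+K\bigr).
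\]
Iterating $\lceil\log k/\log K\rceil$ times and using~\eqref{eq:psi}, we get $\Delta(k)\le\psi^{O(1)}$.

Finally, let $x$ be large. The smallest ball around $x$ of volume greater than $k$ contains a vertex with $|f|\le1$, because $\sum_y\deg(y)f(y)^2\le k$. By $(*)$, $|f(x)|\le\Delta(k)+2$.
\end{proof}

\subsection{The Walk}

The \emph{stage-$t$ walk} runs in continuous time. While at $x$, it performs the following actions.
\begin{itemize}
\item At rate $1$ it picks a uniformly random edge of $G$ at $x$, and crosses it if it belongs to $G_t$.
\item For each $\ell,c\in\calK$, at rate $1/c$ it attempts a jump. It picks each $y\in S_t^{\ell,c}(x)$ with probability $\deg(y)/c$, and no vertex with the remaining probability. It moves to $y$ if $x\in S_t^{\ell,c}(y)$.
\item At rate $1/k$ it stops.
\end{itemize}
Thus the walk moves from $x$ to $y\ne x$ at rate $w_t(x,y)/\deg(x)$. To simulate it, we choose each action with probability proportional to its rate. By Claim~\ref{clm:sets}, the expected number of actions and probes is $O(k\log^2k)$.

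The \emph{footprint} of a walk, or of a portion of a walk, consists of the vertices it visits together with the sets $S_t^{\ell,c}(x)$ of the jumps it makes. A footprint is connected in $G_t$.

\begin{defn}
A large edge $e_t=\{u,v\}$ is \emph{bad} if the following event has probability less than $1/4$: among $r$ stage-$(t-1)$ walks from $u$ and $r$ from $v$, all independent, some footprint from $u$ meets some footprint from $v$. The set of bad edges is denoted by $B$.
\end{defn}

We now give conditions under which footprints meet. Call a random, possibly empty, set $X\subseteq V$ \emph{$r$-colliding} if, for independent copies $X_1,\dots,X_r,X'_1,\dots,X'_r$, with probability at least $1/4$ some $X_i$ meets some $X'_j$. Suppose that the footprint from $u$ can be coupled so as to contain a copy of an $r$-colliding set $X$, and the same holds for $v$ with the same $X$. Then $\{u,v\}$ is not bad.

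Given $X$, call a fixed set $Y$ \emph{heavy} if $\Pr[X\cap Y\ne\emptyset]>1/r$, and \emph{light} otherwise.

\begin{clm}\label{clm:birthday}
Each of the following implies that $X$ is $r$-colliding.
\begin{enumerate}
\item $X$ is heavy with probability at least $1/r$.
\item Two independent copies of $X$ are both light and intersect with probability at least $1/r^2$.
\item $|X|\le1$ always, and $\sum_x\Pr[X=\{x\}]^2\ge1/r^2$.
\end{enumerate}
\end{clm}
\begin{proof}
In the first case, with probability at least $(1-1/e)^2>1/4$ some $X_i$ is heavy and some $X'_j$ meets it. In the second case, let $Z$ count the pairs $(i,j)$ for which $X_i$ and $X'_j$ are light and intersect. Then $\Exp[Z]\ge1$. By lightness, distinct pairs that share an index contribute at most $2\Exp[Z]$ to $\Exp[Z^2]$. So $\Exp[Z^2]\le\Exp[Z]^2+3\Exp[Z]$, and $\Pr[Z>0]\ge\Exp[Z]^2/\Exp[Z^2]\ge1/4$. In the third case, the first condition holds if some singleton is heavy, and the second holds otherwise.
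\end{proof}

\begin{lem}\label{lem:minor}
Let $G$ be $K_h$-minor-free, and let $(u_a)_{a\in A}$ be a finite family of vertices, not necessarily distinct. Consider an experiment that succeeds with probability at least $\gamma>0$. On success it outputs $a,b\in A$ and a connected set $X$ that contains $u_a$ and $u_b$. On failure $X=\emptyset$. If each pair $(a,b)$ is output with probability at most $|A|^{-2}$, then $X$ is $r$-colliding for every $r\ge27\kappa\gamma^{-6}$.
\end{lem}
\begin{proof}
Suppose not. By exchanging $a$ and $b$ with probability $1/2$, we may assume that $W(a,b)=|A|^2\Pr[(a,b)\text{ is output}]\in[0,1]$ is symmetric.

Let $z=\lceil8\kappa\gamma^{-4}\rceil$. Subdivide each edge of $K_z$ twice, turning it into a \emph{route} of three edges. Label every node of the resulting graph by an independent uniform element of $A$. Given the labels, assign sets to the edges independently as follows. With probability $W(a,b)$, an edge with labels $a,b$ gets a sample of $X$ conditioned on the output $(a,b)$. Otherwise it gets $\emptyset$. Each of these sets is distributed as $X$, and two edges with no common node have independent sets.

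View $W$ as an operator on functions on $A$, with the uniform probability measure. The three sets of a route are all nonempty with probability
\[
 \langle\one,W^3\one\rangle\ge\langle\one,W^4\one\rangle\ge\langle\one,W\one\rangle^4\ge\gamma^4 .
\]
The first inequality uses $0\le W(a,b)\le1$. The second is Jensen's inequality for the spectral measure of $\one$.

Discard every route that has an empty or a heavy set. For every two edges with no common node whose sets are light and intersect, discard a route containing one of them. There are $P=\binom z2$ routes, and $r\ge3z\gamma^{-2}$. By Claim~\ref{clm:birthday}, the expected number of surviving routes is at least
\[
 P\Bigl(\gamma^4-\frac3r-\frac{9P}{2r^2}\Bigr)\ge\frac{P\gamma^4}{2}>\kappa z .
\]

Fix an outcome with more than $\kappa z$ surviving routes. For each original node $i$ on a surviving route, let $C_i$ be the union of the sets of the surviving edges at $i$. These sets share a vertex, so $C_i$ is connected. Surviving edges with no common node have disjoint sets, so the $C_i$ are pairwise disjoint. The middle set of a surviving route from $i$ to $j$ is connected and meets $C_i$ and $C_j$. It avoids every other $C_l$ and every other surviving middle set. Thus $G$ has a minor with at most $z$ vertices and more than $\kappa z$ edges, contrary to Theorem~\ref{thm:mader}.
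\end{proof}

\subsection{A Potential Function}

This subsection does not use the excluded minor. Fix an endpoint $u_a$ of every edge $a$. For $A\subseteq E$ define
\[
 \mu_t(A)=\max_{f\ne0}\frac{\sum_{a\in A}f(u_a)^2}{M_t(f)} .
\]
This quantity is nonincreasing in $t$ and subadditive in $A$. Let $\mu(A)=\mu_t(A)$, where $e_t$ is the last edge of $A$, and let $\mu(\emptyset)=0$.

For the analysis we attach a clock to each $a\in A$. Given a parameter $\theta>0$, the clock of $a$ rings at rate $\theta/\deg(u_a)$ while the walk is at $u_a$. The clocks do not affect the walk. Let $p_x^i(a)$ be the probability that the stage-$t$ walk from $x$ has an $i$th ring before it stops, and that this ring comes from $a$.

Let $U$ be the $V\times A$ matrix whose column $a$ is $\one_{u_a}$, and let $H=(M_t+\theta UU^\top)^{-1}$. The walk killed at its first ring has generator $-\mathrm{diag}(\deg)^{-1}H^{-1}$. So, started at $x$, it spends expected time $H(x,y)\deg(y)$ at $y$. It follows that
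\[
 p_x^1=\theta U^\top H\one_x\quad\text{and}\quad p_x^i=R^{i-1}p_x^1,\qquad\text{where } R=R(A,t)=\theta U^\top HU .
\]
The matrix $R$ is symmetric, entrywise nonnegative and substochastic, and $p_{u_a}^i=R^i\one_a$. The Woodbury identity gives
\begin{equation}\label{eq:wood}
 R=I-(I+\theta U^\top M_t^{-1}U)^{-1},\qquad\text{where }\|U^\top M_t^{-1}U\|=\mu_t(A).
\end{equation}
In particular, $0\preceq R\preceq I$ and $R\preceq\theta U^\top M_t^{-1}U$.

\begin{lem}\label{lem:pot}
Let $\lambda\ge1$ be an integer, $\tau=60\lambda^2+1$ and $s=(\tau+1)/2$. Let $A$ be a set of $N\le2^\lambda$ large edges with $\mu(A)\ge40\tau^2\rho$, and put $\theta=\tau/\mu(A)$. Then some edge $e_t=\{u,v\}\in A$ has the following property. For the stage-$(t-1)$ walk with clocks on $A'=A\cap\{e_1,\dots,e_t\}$, the matrix $R=R(A',t-1)$ and the entrywise minimum $p=\min\{p_u^s,p_v^s\}$ satisfy
\[
 \|p\|^2\ge\|R^{2\lambda}p\|^2\ge\frac1{24\tau N}.
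\]
In particular, this edge is not bad if $r^2\ge24\tau N$.
\end{lem}
\begin{proof}
Insert the edges of $A$ in order. After inserting $e_t$, the \emph{potential} is $\tr R(A',t)^\tau$, where $A'=A\cap\{e_1,\dots,e_t\}$. It starts at $0$. By~\eqref{eq:wood}, its final value is at least $(\tau/(\tau+1))^\tau>1/3$.

Consider the insertion of $e=e_t=\{u,v\}$, where $u=u_e$. Let $\Phi$ and $\Phi'$ be the potentials before and after it. Put $R=R(A',t-1)$ and $\alpha=R^\tau(e,e)$, and let $U$ and $H$ be the matrices that define $R$.

We first account for the new clock. Let $R^-$ be $R$ with row and column $e$ deleted. Adding a clock and advancing the stage both decrease $H$ in the semidefinite order. So $R^-$ is dominated by the matrix that defines $\Phi$, and $\tr(R^-)^\tau\le\Phi$ by Claim~\ref{clm:trace}. Now $\tr R^\tau$ is a sum of nonnegative terms indexed by closed sequences of length $\tau$ in $A'$. The sequences that contain $e$ contribute at most $\tau\alpha$. Hence $\tr R^\tau\le\Phi+\tau\alpha$.

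We next account for the new edge. Let $b=\one_u-\one_v$. Since $e$ is large, Lemma~\ref{lem:res} gives
\[
 b^\top Hb\le b^\top M_{t-1}^{-1}b=\max_{f\ne0}\frac{(f(u)-f(v))^2}{M_{t-1}(f)}\le4\rho .
\]
By~\eqref{eq:mono} and the Sherman--Morrison formula,
\[
 (M_t+\theta UU^\top)^{-1}\preceq H-\frac{Hbb^\top H}{5\rho},
 \qquad\text{so}\qquad
 R(A',t)\preceq R-\frac{(p_u^1-p_v^1)(p_u^1-p_v^1)^\top}{5\theta\rho}.
\]
Since $\tau-1=2(s-1)$, Claim~\ref{clm:trace} now yields
\[
 \Phi'-\Phi\le\tau\alpha-\frac{\|p_u^s-p_v^s\|^2}{5\theta\rho}.
\]

Choose an insertion with $\Phi'-\Phi\ge1/(3N)$. For this insertion,
\[
 \alpha\ge\frac1{3\tau N}\qquad\text{and}\qquad\|p_u^s-p\|^2\le\|p_u^s-p_v^s\|^2\le5\theta\rho\tau\alpha\le\frac\alpha8 .
\]
Jensen's inequality for the spectral measure of $\one_e$ gives
\[
 \|R^{2\lambda}p_u^s\|^2=R^{\tau+4\lambda+1}(e,e)\ge\alpha^{1+(4\lambda+1)/\tau}\ge\frac\alpha2 .
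\]
The last step uses $(4\lambda+1)\log(3\tau N)\le5\lambda\cdot9\lambda\le\tau$. Since $\|R\|\le1$, we conclude that $\|p\|\ge\|R^{2\lambda}p\|\ge\sqrt{\alpha/2}-\sqrt{\alpha/8}=\sqrt{\alpha/8}$. This is the stated inequality.

For the last assertion, let $X=\{u_a\}$ with probability $p(a)$ for each $a\in A'$, and let $X=\emptyset$ otherwise. Since $p\le p_u^s$ and $p\le p_v^s$, the footprint from either endpoint can be coupled to contain $X$. If $r^2\ge24\tau N$, then $X$ is $r$-colliding by the third part of Claim~\ref{clm:birthday}.
\end{proof}

\subsection{Bounding the Number of Bad Edges}

Throughout this subsection $G$ is $K_h$-minor-free. Our goal is the following bound.

\begin{lem}\label{lem:bad}
There is a choice of $r=h\psi^{O(1)}$, depending only on $h$, $d$ and $k$, for which $|B|\le\psi^{O(1)}m/k$.
\end{lem}

We first pass to a set of bad edges whose size does not depend on $n$.

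\begin{clm}\label{clm:local}
There is $A_0\subseteq B$ with $\mu(A_0)\ge|B|k/(6m)$ and $|A_0|\le N_0$, where $N_0=\kappa^2(dk)^{O(1)}$ depends only on $h$, $d$ and $k$.
\end{clm}
\begin{proof}
Apply Theorem~\ref{thm:sep} repeatedly to the components with more than $T$ vertices. Charge each separator evenly to the vertices of its component. The components that contain a given vertex shrink geometrically, so its total charge is $O(h\sqrt{(\log T)/T})$. For a suitable $T=\kappa^2(dk)^{O(1)}$, the set $Z$ of removed vertices therefore satisfies $|Z|(d+|\calK|^2)\le n/k$.

Partition $V$ into the components of $G-Z$ and the singletons of $Z$. An edge between two parts is incident to $Z$. If $x$ and $y$ lie in different parts and are $(\ell,c)$-linked at stage $m$, then the connected set $S_m^{\ell,c}(x)$ contains some $z\in Z$. The $(\ell,c)$-links at $x$ have total weight at most $\deg(x)/c$. So, by Claim~\ref{clm:sets}, each triple $(z,\ell,c)$ accounts for weight at most $1$. The total weight between different parts is thus at most $n/k\le2m/k$. Summing over the parts $P$, we get $\sum_PM_m(\one_P)\le6m/k$.

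The sets $A_P=\{a\in B:u_a\in P\}$ partition $B$, so one of them satisfies $|A_P|/M_m(\one_P)\ge|B|k/(6m)$. For this set, $\mu(A_P)\ge\mu_m(A_P)\ge|B|k/(6m)$ and $|A_P|\le dT$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bad}]
Let $\lambda=\lceil\log N_0\rceil=O(\log(hdk))$, and let $\tau$ and $s$ be as in Lemma~\ref{lem:pot}. Put
\[
 \gamma=\frac1{81\cdot216\,\tau\psi^3}\qquad\text{and}\qquad r=\lceil27\kappa\gamma^{-6}\rceil=h\psi^{O(1)}.
\]
Start with $A=A_0$. As long as $|A|>\kappa^2$ and some $S\subseteq A$ has $|S|\le|A|/\psi$ and $\mu(S)>\mu(A)/(8\tau)$, replace $A$ by $S$. There are $O(1+\log(dk)/\log\psi)$ replacements. By~\eqref{eq:psi}, the final set satisfies $\mu(A)\ge\mu(A_0)/\psi^{O(1)}$. It therefore suffices to prove that $\mu(A)<40\tau^2\rho$.

Suppose otherwise. Let $N=|A|$, and take $\theta$, $e_t=\{u,v\}$, $A'$, $R$ and $p$ from Lemma~\ref{lem:pot}. We show that $e_t$ is not bad, which contradicts $A\subseteq B$. If $N\le\kappa^2$, then $r^2\ge24\tau N$ and we are done. So assume that $N>\kappa^2$.

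We first show that the powers of $R$ have small entries. Let $S\subseteq A'$ with $|S|\le N/\psi$. By~\eqref{eq:wood}, Lemma~\ref{lem:res} and the choice of $A$, the principal submatrix of $R$ on $S$ has norm at most
\[
 \theta\mu_{t-1}(S)\le\theta\bigl(\mu(S\setminus\{e_t\})+\rho\bigr)\le\frac18+\frac1{40\tau}\le\frac14 .
\]
Let $g\ge0$ be a vector with $\|g\|_1\le1$. Write $g=g_1+g_2$, where $g_1$ keeps the entries that are at least $\psi/N$. The support of $g_1$ has size at most $N/\psi$, so $\|Rg_1\|^2\le g_1^\top Rg_1\le\|g\|^2/4$. Also $\|g_2\|^2\le\psi/N$. Hence $\|Rg\|\le\|g\|/2+\sqrt{\psi/N}$. Iterating, we get $\|R^\lambda\one_a\|\le3\sqrt{\psi/N}$ for every $a\in A'$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:flat}
 R^i(a,b)\le9\psi/N\qquad\text{for all }a,b\in A'\text{ and }i\ge2\lambda .
\end{equation}
In particular, all entries of $p$ and of $R^{2\lambda}p$ are at most $9\psi/N$. Lemma~\ref{lem:pot} then gives
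\begin{equation}\label{eq:mass}
 \|R^{2\lambda}p\|_1\ge\frac{\|R^{2\lambda}p\|^2}{\|R^{2\lambda}p\|_\infty}\ge\frac1{216\,\tau\psi}.
\end{equation}

Now run the stage-$(t-1)$ walk from $x\in\{u,v\}$. Suppose that it has an $s$th ring $a$ and an $(s+2\lambda)$th ring $b$. Then, with probability $p(a)/(81\psi^2p_x^s(a))$, output $a$, $b$ and the footprint $X$ of the portion between these two rings. In all other cases fail. By the strong Markov property, the law of the output is the same for $x=u$ and for $x=v$. The pair $(a,b)$ is output with probability
\[
 \frac{p(a)R^{2\lambda}(a,b)}{81\psi^2}\le\frac1{N^2}\le\frac1{|A'|^2},
\]
by~\eqref{eq:flat}. The success probability is at least $\gamma$, by~\eqref{eq:mass}. Lemma~\ref{lem:minor} shows that $X$ is $r$-colliding, so $e_t$ is not bad.
\end{proof}

\subsection{The Local Algorithm}\label{sub:local}

Each edge has its own string of random bits. These strings are generated from the seed so as to be pairwise independent.

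\begin{algorithm}[ht]
\caption{\textbf{(Sparse Spanning Graph)}}\label{alg:main}
\textbf{Input:} An edge $e_t=\{u,v\}$, and the parameters $k$ and $r$.\\
\textbf{Output:} Accept or reject.
\begin{enumerate}
\item\label{st:small} Explore the components of $u$ and of $v$ in $G_{t-1}$, stopping each search once the volume exceeds $k$. If one search exhausts its component, reject if this component contains both $u$ and $v$, and accept otherwise.
\item Perform $\Theta(\log(d/\eps))$ independent trials. In each trial:
\begin{enumerate}
\item Run $r$ stage-$(t-1)$ walks from $u$ and $r$ from $v$. Abandon the trial if the number of actions and probes exceeds a budget of $\Theta(rk\log^2k)$.
\item If a footprint from $u$ meets a footprint from $v$, reject.
\end{enumerate}
\item If no trial rejected, accept.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An edge $e_t$ is rejected only if its endpoints are connected in $G_{t-1}$. So $G'$ always contains the spanning tree produced by Kruskal's algorithm. The edges accepted in Step~\ref{st:small} belong to this tree. All other accepted edges are large.

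Take the budget to be eight times our bound on the expected work of a trial. By Markov's inequality, a trial rejects a large edge that is not bad with probability at least $1/4-1/8$. Making each random choice with $O(\log(qd))$ bits changes this probability negligibly. We can thus ensure that such an edge is accepted with probability at most $\eps^2/(16d)$. By pairwise independence, the number of these accepted edges has expectation and variance at most $\eps^2n/32$. By Chebyshev's inequality it is less than $\eps n/2$ with probability at least $1-1/n$. It remains to ensure that $|B|\le\eps n/2$.

Let $\bar d=\min\{d,2\kappa\}$, so that $2m\le\bar dn$. Let $k$ be the least power of two above $(\bar d/\eps)\Psi^C$, for a constant $C\ge2$. Then $\log(dk)=O(\log(d/\eps)+C\log\Psi)$ and $\log\log(hdk)=O(\log C\cdot\log\log(hd/\eps))$. Therefore
\begin{equation}\label{eq:choice}
 \psi\le\Psi^{O(\sqrt{C\log C})}.
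\end{equation}
Choose $r$ by Lemma~\ref{lem:bad}. For a large enough absolute constant $C$ we get $|B|\le\psi^{O(1)}m/k\le\eps n/2$.

The number of probes is $O(rk\log^2k\cdot\log(d/\eps))=(h/\eps)\min\{d,h\}\Psi^{O(1)}$. All computation on the probed data takes polynomial time. Each edge uses $O(q\log(qd))$ random bits. Pairwise independent strings of this length are obtained from a random affine function over a field of characteristic two, which gives the stated seed length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
If $\eps n<1$, we can afford to read the whole graph. Otherwise put $h=n$ in the definitions of $\Psi$ and $\psi$. Lemmas~\ref{lem:res} and~\ref{lem:pot} hold for every graph. Let $N=\lceil\eps n/2\rceil$, $\lambda=\lceil\log n\rceil$, $\tau=60\lambda^2+1$ and $r=\lceil\sqrt{24\tau N}\,\rceil$. As in~\eqref{eq:choice}, we can choose $k=(d/\eps)\Psi^{O(1)}$ with $\eps k/(2d)\ge40\tau^2\rho$.

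Suppose that $A$ is a set of $N$ bad edges. The constant function shows that $\mu(A)\ge Nk/(2m)\ge40\tau^2\rho$. By Lemma~\ref{lem:pot} some edge of $A$ is not bad, a contradiction. Hence $|B|<\eps n/2$, and the previous proof gives correctness. The number of probes is $rk\Psi^{O(1)}=d\sqrt{n/\eps}\,\Psi^{O(1)}$.
\end{proof}

Both proofs work for any order in which the algorithm can compare edges. In a weighted graph we may order the edges by weight. Then $G'$ contains a minimum spanning tree.

\section{A Spanner with Small Stretch}

\begin{thm}\label{thm:spanner}
There is an $(\eps,q,\delta)$-local sparse spanning graph algorithm for $K_h$-minor-free graphs with $q=\tilde O((h/\eps)^2d^3)$ and $\delta=\tilde O((h/\eps)^2)/n$ whose output always has stretch $\tilde O(h/\eps)$. Its seed has $\tilde O(h/\eps)\log n$ bits.
\end{thm}

As in~\cite{LRR16}, we partition the graph into connected parts and keep one edge between each two adjacent parts. Our parts come from cutting a forest into subtrees, in the spirit of Frederickson~\cite{Fre85}.

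\begin{proof}
Let $s$ be the least power of two above $33\kappa/\eps$, and let $\ell=\lceil s\ln s\rceil$. If $n\le\ell$, read $G$ and use a spanning tree. Otherwise let $F$ consist of the edges $e_t$ that join two components of $G_{t-1}$, at least one of which has fewer than $\ell$ vertices. Then $F$ is a forest, and membership in $F$ can be decided with $O(\ell d)$ probes. Every tree of $F$ has at least $\ell$ vertices, since otherwise the first edge leaving its vertex set would belong to $F$.

The incidence lists determine an Euler tour of each tree, that is, a cyclic order on its directed edges (\emph{arcs}). Choose each arc with probability $1/s$, in a $2\ell$-wise independent manner. A random polynomial does this with a seed of $O(\ell\log n)$ bits. \emph{Mark} an arc if it is chosen, or if none of the $\ell$ consecutive arcs starting with it is chosen. Any $\ell$ consecutive arcs then include a marked one. The number of marked arcs has expectation at most $4n/s$ and variance at most $8\ell n/s$. So it is at most $8n/s$, except with probability $O(\ell s/n)$.

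An edge is marked if one of its arcs is. Call an edge of $F$ \emph{essential} if it is marked or has a marked edge on each side. A \emph{branch vertex} is a vertex with at least three essential edges. Cut all marked edges and all essential edges at branch vertices. The remaining subtrees are the \emph{parts}.

In each tree the essential edges form a subtree whose leaf edges are marked. Hence the number of cut edges is at most four times the number of marked edges, and with probability $1-O(\ell s/n)$ there are at most $33n/s$ parts. Let $E'$ consist of $F$ and the first edge between each two adjacent parts. By Theorem~\ref{thm:mader}, applied to the graph with the parts contracted, $|E'|<(1+\eps)n$ with this probability.

A part with a branch vertex is incident to at most $d$ cut edges, all at that vertex. Any other part is incident to one or two cut edges. The arcs of a part with $i$ incident cut edges form at most $i$ unmarked intervals of the tour. Thus every part has $O(d\ell)$ vertices and diameter at most $2\ell$. The stretch is therefore at most $4\ell+1$.

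To answer a query we find the parts of its endpoints. Whether an edge of $F$ is essential can be decided by following the tour for $O(\ell)$ steps from each of its arcs. When growing a part, we examine the far endpoint of an essential edge only if the near endpoint is not a branch vertex. These searches stay in the part, except for $O(\ell)$ steps beyond each cut edge and $O(d\ell)$ steps around at most two far endpoints. So they visit $O(d\ell)$ distinct vertices. Testing all edges at these vertices for membership in $F$ takes $O(\ell^2d^3)$ probes.
\end{proof}

\appendix
\section{An almost matching lower bound}

\begin{thm}\label{thm:lower}
There is a constant $\eps_0>0$ such that the following holds for all $\eps\le\eps_0$, $d\ge3$ and $h\ge4$. Suppose that for all large $n$ there is an $(\eps,q,\eps/d)$-local sparse spanning graph algorithm for $K_h$-minor-free graphs of maximum degree at most $d$. Then
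\[
 q\ge\frac h\eps\cdot\min\{d,h,1/\eps\}\cdot2^{-O(\sqrt{\log(1/\eps)})}.
\]
\end{thm}

The instance consists of blocks whose exits are hard to find. It is not enough to show that one query rarely finds a cycle through several blocks, since the many queries in a block might share this work. We therefore study the expected number of accepted edges as a function of the size of a group of blocks.

\begin{proof}
Fix $\eps,d,h,q$ and let $n\to\infty$. Put $j=\lceil\sqrt{\log(1/\eps)}\,\rceil$. On every legal input, $\Exp[|E'|]\le(1+2\eps)n$.

\paragraph{Completing a view.}
Suppose that a bounded number of queries, with one seed, are answered from a $K_h$-minor-free graph of degree at most $d$. This graph may be infinite or disconnected, provided that each component has at least $n$ vertices. Let $X$ be a subgraph of bounded size that contains the queried edges and everything the probes revealed. At each vertex of $X$, replace every edge outside $X$ by an edge to a new leaf. Join one such leaf from each component by a path, and extend the path until there are $n$ vertices. The result is a legal input that gives the same answers, and all its cycles lie in $X$.

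In particular, a query can reject its edge only after seeing a cycle through it. A chain of cycles of length $\lfloor1/(4\eps)\rfloor$, joined by bridges, now shows that $q=\Omega(1/\eps)$. This proves the theorem when $h\le2^{Cj}$. From now on let $h>2^{Cj}$, where $C$ is a large constant.

\paragraph{The instance.}
Let $s_0=\lfloor1/(\eps j2^{j+5})\rfloor$ and $b=\min\{d-1,\lfloor h/4\rfloor,\lfloor s_0/16\rfloor\}\ge2$. To build a \emph{block}, take a path made of four \emph{sections}. Each section consists of $\lfloor s_0/(16b)\rfloor$ runs of $2b$ consecutive vertices. Within each run, join every two vertices whose positions have the same parity. This adds $\nu=\Omega(s_0b)$ edges to each section.

In each section, delete one of the added edges, $\{x,y\}$, chosen uniformly at random. Give its place in the list of $y$ to a new pendant vertex. Its place in the list of $x$ becomes a \emph{port}, which will hold an edge to another block. A block has four ports and $s\le s_0$ vertices.

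Let $N$ be the largest multiple of $\mathrm{lcm}(1,\dots,j)=2^{O(j)}$ that is at most $h^2/20$. Then $N\ge h^2/40$. For $1\le g\le j$, a \emph{group of type $g$} has $N/g$ independent blocks and two independent, uniformly random cyclic orders on them. For $i=1,2$, join port $2i-1$ of each block to port $2i$ of its successor in order $i$. One uniformly random block is the \emph{root}.

Take $gT$ independent groups of each type $g$, where $T\to\infty$, and arrange them in a uniformly random sequence. Join the last path vertex of each root to the first path vertex of the next root. Finally, label the $n=jTNs$ vertices uniformly at random.

This graph is connected and has degree at most $d$. To see that it has no $K_h$ minor, complete the four port vertices of each block to a clique. Each block is then $K_{2b+5}$-minor-free, since without these four vertices its runs are joined only by bridges. The port vertices of a group span at most $8N<\binom h2$ edges. The group is a clique-sum of these graphs, and different groups are joined by bridges. Neither operation creates a $K_h$ minor.

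\emph{Charge} to each block its inner edges and the two edges to its successors. There are at most $\eps^{-2}$ of these. Let $F(g)$ be the expected number of accepted edges charged to a uniformly random block of type $g$. Each group is connected in $G'$, so $F(g)\ge s-g/N$. Also $\sum_gF(g)\le j(1+2\eps)s$. Therefore
\begin{equation}\label{eq:F}
 |F(g)-s|\le2\eps sj+j^2/N\le2^{-j-3}\qquad(1\le g\le j).
\end{equation}

\paragraph{Hiding the type.}
A query to an edge charged to a random block of type $g$ can be simulated by a procedure that explores only the group of this block and does not know $g$. The procedure draws an independent copy of the whole instance. It gives each vertex a fresh random label when the vertex is first seen. If the algorithm probes an unused label, the procedure assigns that label to a uniformly random unseen vertex of the copy. If the root of the group is seen, the procedure splices the group into the copy at a uniformly random place in the sequence.

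Deleting a random group of type $g$ from the copy and inserting ours gives the true distribution. So the simulation can err only if it touches the deleted group or its place, if it touches the place of the splice before seeing the root, or if an unused label should have fallen in our group. These events have probability $o(1)$.

We reveal to the procedure the block and position of every vertex it sees in the group. A port is \emph{found} when a probe first hits one of the two list positions of its deleted edge, unless the port is already known. We then reveal the block behind it, the port through which that block is entered, and whether that block is the root. The four ports of the initial block count as found at the start.

At most $2q/\nu$ sections receive more than $\nu/2$ probes. A probe to a section that has so far received at most $\nu/2$ probes finds a port with conditional probability at most $2/\nu$. By the Chernoff bound, there is $J=O(q/\nu+\log(1/\eps))$ such that more than $J$ ports are found with probability at most $\eps^4$. When this happens we stop and accept. We shall prove that
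\begin{equation}\label{eq:NJ}
 N\le2^{O(j)}J^2 .
\end{equation}
We may assume that $N\ge8jJ^2$.

\paragraph{Extrapolating to an infinite tree.}
Let $f(x)$ be the expected number of charged edges that the stopped procedure accepts when the group has $1/x$ blocks. Stopping changes this expectation by at most $\eps^2$. By~\eqref{eq:F}, $|f(g/N)-s|\le2^{-j-2}$ for $1\le g\le j$.

The size of the group affects at most $J+1$ random choices in a run: whether the initial block is the root, and which block lies behind each port that is found. If $i$ edges of a cyclic order are known, the block behind a new port of that order is uniform among $1/x-i-1$ candidates. So each choice has at most $J+2$ \emph{exceptional} outcomes, namely a block already seen or the root. Each of them has probability of the form $x/(1-i'x)$ with $0\le i'\le J+1$. The remaining probability goes to a single outcome, a new block that is not the root.

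These formulas extend $f$ to a rational function of $x$. For complex $|x|\le1/(4J^2)$, the absolute values of the weights of each choice sum to $1+O(1/J)$. Hence $f$ is analytic on this disc, and $|f|=O(\eps^{-2})=O(4^{j^2})$ there.

At $x=0$ no exceptional outcome occurs, and the procedure explores an infinite tree of blocks with no root. Run it on all the edges charged to the initial block, with one seed, one tree, one copy and one labeling. Sharing the labeling changes the law of each run by $o(1)$. Now complete the joint view. In the resulting legal input, the four edges that leave the block are bridges. So the two charged bridges and a spanning tree of the block must be accepted. Thus $f(0)\ge s+1-o(1)$.

Finally, take a $j$th finite difference and apply Cauchy's estimate on discs of radius $1/(8J^2)$:
\[
 \frac12\le\sum_{g=0}^j(-1)^g\binom jg\bigl(f(g/N)-s\bigr)
 \le N^{-j}\max_{0\le x\le j/N}|f^{(j)}(x)|
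 \le O(4^{j^2})\Bigl(\frac{8jJ^2}{N}\Bigr)^j .
\]
This proves~\eqref{eq:NJ}. It follows that $J\ge h2^{-O(j)}$, with an implied constant that does not depend on $C$. For large $C$ the term $\log(1/\eps)$ in $J$ is negligible, so $q\ge\nu h2^{-O(j)}$. Since $\nu\ge\eps^{-1}\min\{d,h,1/\eps\}2^{-O(j)}$, the theorem follows.
\end{proof}

\end{document}
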